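\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Id}{\mathbb I}
\newcommand{\CN}{\mathcal N}
\newcommand{\CU}{\mathcal U}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CT}{\mathcal T}
\newcommand{\Wo}{\mathring W^1_2}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\title{Low Mach Number Limit of Strong Solutions\\ with No-Slip Walls and Ill-Prepared Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the compressible Navier--Stokes equations at low Mach number in a bounded domain, with the no-slip condition and large ill-prepared data. We prove that strong solutions exist on a time interval independent of the Mach number. In two dimensions they are global. The density may be discontinuous and may have variations that do not vanish with the Mach number: arbitrary ones in two dimensions, small ones in three. Under a spectral condition on the initial density alone, the wall damps the acoustic waves and the limit solves the inhomogeneous incompressible system. The proof uses Lagrangian coordinates and the exponential decay of a linearized problem on the time scale of the squared Mach number.
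\end{abstract}

\section{Introduction}

We consider a viscous compressible fluid in a bounded, connected, smooth domain $\Omega\subset\R^d$, $d\in\{2,3\}$, at Mach number $\ep\in(0,1]$. The equations are
\begin{subequations}\label{S}
\begin{align}
&\partial_t\rho+\Div(\rho u)=0,\qquad \partial_tZ+\Div(Zu)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)-Lu+\ep^{-2}\nabla p(Z)=0,\\
&u|_{\partial\Omega}=0,\qquad (\rho,Z,u)|_{t=0}=(\rho_0,Z_0,u_0).
\end{align}
\end{subequations}
Here $Lu=\mu\Delta u+\nu\nabla\Div u$ with fixed $\mu>0$ and $\nu\ge0$. The pressure $p$ is smooth on $(0,\infty)$ with $p'>0$, and we normalize $p'(1)=1$.

System \eqref{S} contains three models.
\begin{itemize}
\item If $\rho_0=Z_0$, then $\rho=Z$, and \eqref{S} is the barotropic Navier--Stokes system.
\item In general it describes a gas whose entropy, a function of $Z/\rho$, is transported.
\item It is the two-fluid system with algebraic pressure closure for two gases with laws $p^\pm=(c^\pm\rho^\pm)^\gamma$. If $R,Q$ are the partial densities, then $\rho=R+Q$ and $Z=c^+R+c^-Q$.
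\end{itemize}

We introduce
\[
q=\frac{p(Z)-p(1)}{\ep},\qquad \theta=\Div u,\qquad w=\ep\dot u,\qquad K=Zp'(Z),
\]
where $\dot f=\partial_tf+u\cdot\nabla f$. The equations for $Z$ and $u$ become
\begin{equation}\label{S2}
\ep\dot q+K\theta=0,\qquad \rho w+\nabla q=\ep Lu.
\end{equation}
We assume that the mean value of $Z_0$ is $1$ and that, for some $M\ge2$,
\begin{equation}\label{data}
M^{-1}\le\rho_0\le M,\qquad u_0|_{\partial\Omega}=0,\qquad
\|u_0\|_{W^2_2}+\|q_0\|_{W^1_4}\le M.
\end{equation}
The data may depend on $\ep$, and $\rho_0$ is only measurable. They are \emph{ill-prepared}: $\Div u_0$ and $\nabla q_0$ may be of order one, and then $\partial_tu$ is of order $\ep^{-1}$.

\subsection{Notation}

We write $\|\cdot\|_k$ for the norm of $L_k(\Omega)$, and $L_a(I;Y)$ or $L_aY$ for Bochner spaces. The space $\Wo$ consists of the $W^1_2$ functions with zero trace, and $V$ of the solenoidal fields in $\Wo$. By $\PP$ we denote the Helmholtz projection. We use $(\nabla u)_{ij}=\partial_ju_i$ and sum over repeated indices. Put
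\[
r=\frac8d,\qquad s=\frac8{4-d},\qquad\text{so that}\quad \frac1r+\frac1s=\frac12.
\]
A \emph{strong solution} on $[0,T]$ is a solution of \eqref{S} with $\rho,Z$ bounded above and away from zero, and
\[
Z\in C([0,T];W^1_4),\quad u\in C([0,T];\Wo)\cap L_\infty W^2_2\cap L_rW^2_4,\quad
\dot u\in C([0,T];L_2)\cap L_2\Wo.
\]
We measure it by
\begin{equation}\label{defN}
\begin{aligned}
N(t)&=\|w\|_2+\|\theta\|_2+\|\nabla q\|_2+\ep^{d/4}\|\nabla q\|_4+\ep\|u\|_4^{2d},\\
\CN(I)&=\sup_IN+\|\nabla w\|_{L_2(I;L_2)}+\|\nabla q\|_{L_r(I;L_4)},\qquad
\CU(I)=\|u\|_{L_s(I;L_4)},
\end{aligned}
\end{equation}
where $I$ is a time interval. By \eqref{S2} and \eqref{data}, $N(0)\le N_*$ for a constant $N_*\geq1$ independent of $\ep$. Unless stated otherwise, constants depend only on $\Omega,\mu,\nu,p$ and $M$.

\subsection{Main results}

The first result gives global solutions for large data in the plane.

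\begin{thm}\label{t:2d}
Let $d=2$. For every $M$ there exist $\ep_0,C>0$ such that, for $\ep\le\ep_0$ and data satisfying \eqref{data}, problem \eqref{S} has a unique strong solution on $[0,\infty)$, and
\[
\CN(0,\infty)+\CU(0,\infty)\le C.
\]
\end{thm}

In three dimensions the time of existence does not depend on the Mach number.

\begin{thm}\label{t:3d}
Let $d=3$. There is $\eta=\eta(\Omega,\mu)>0$ with the following property. For every $M$ there exist $T,\ep_0,C>0$ such that, if $\ep\le\ep_0$, \eqref{data} holds and $\|\rho_0-1\|_\infty\le\eta$, then \eqref{S} has a unique strong solution on $[0,T]$, and
\[
\CN(0,T)+\CU(0,T)\le C.
\]
\end{thm}

In the barotropic case the condition on $\rho_0$ holds automatically for small $\ep$.

The expected limit is the inhomogeneous incompressible system
\begin{equation}\label{INS}
\begin{aligned}
&\partial_t\bar\rho+\Div(\bar\rho\bar u)=0,\qquad \Div\bar u=0,\qquad \bar u|_{\partial\Omega}=0,\\
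&\partial_t(\bar\rho\bar u)+\Div(\bar\rho\bar u\otimes\bar u)-\mu\Delta\bar u+\nabla\pi=0.
\end{aligned}
\end{equation}
Suppose that, as $\ep\to0$,
\begin{equation}\label{dataconv}
\rho_0^\ep\to\bar\rho_0\ \text{ in }L_1,\qquad u_0^\ep\rightharpoonup u_0\ \text{ in }L_2.
\end{equation}
Let $\bar u_0$ be the projection of $u_0$ onto $\PP L_2$, orthogonal in $L_2(\bar\rho_0\,dx)$. Let $\mathcal A$ be the Neumann realization of $-\Div(\bar\rho_0^{-1}\nabla\,\cdot)$ in $L_2$. We use the following condition.
\begin{itemize}
\item[(H)] No eigenfunction of $\mathcal A$ with positive eigenvalue has a trace that is constant on each component of $\partial\Omega$.
\end{itemize}

\begin{thm}\label{t:lim}
Let $T<\infty$. Let $(\rho^\ep,Z^\ep,u^\ep)$ be strong solutions with data satisfying \eqref{data} and \eqref{dataconv}, such that $\CN(0,T)+\CU(0,T)$ is bounded as $\ep\to0$. Assume {\rm(H)}. Then every sequence $\ep\to0$ has a subsequence along which
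\[
\rho^\ep\to\bar\rho\ \text{ in }C([0,T];L_2),\qquad (u^\ep,q^\ep)\to(\bar u,0)\ \text{ in }L_2(0,T;L_2),
\]
and $u^\ep\to\bar u$ in $L_{2,\rm loc}((0,T);W^1_2)$. The limit is a weak solution of \eqref{INS} with data $(\bar\rho_0,\bar u_0)$. It satisfies the energy equality, and $\bar u\in C([0,T];L_2)\cap L_2V\cap L_sL_4$.
\end{thm}

Finally, in three dimensions the compressible flow lives as long as the incompressible one stays regular.

\begin{thm}\label{t:long}
Let $d=3$, and let the data satisfy the assumptions of Theorem \ref{t:3d}, \eqref{dataconv} and {\rm(H)}, with $\bar\rho_0\equiv1$. Let $0<T\le\infty$. Suppose that the incompressible Navier--Stokes equations with initial value $\PP u_0$ have a weak solution $\bar u\in L_2(0,T;V)\cap L_\infty(0,T;L_4)$. Then, for all small $\ep$, the strong solution of \eqref{S} exists up to time $T$, and $\CN(0,T)+\CU(0,T)$ is bounded independently of $\ep$.
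\end{thm}

\begin{rmk}
For constant $\bar\rho_0$, (H) is the condition of \cite{DGLM}, and it fails in a ball. It holds if $\bar\rho_0$ is constant near a boundary point at which $\partial\Omega$ is not real-analytic, provided that $\bar\rho_0$ is Lipschitz or $d=2$. Indeed, an eigenfunction violating (H) has Cauchy data $(c,0)$ near that point. If $c\ne0$, the boundary is analytic there by \cite{KN}. If $c=0$, the eigenfunction vanishes by unique continuation; see \cite{Ale} for measurable coefficients in the plane.
\end{rmk}

\subsection{Discussion}

The low Mach number limit of strong solutions goes back to Klainerman and Majda \cite{KM}. Without boundaries, ill-prepared data are treated for instance in \cite{Da,Al}. For weak solutions of the barotropic system we refer to Lions and Masmoudi \cite{LM}. Desjardins, Grenier, Lions and Masmoudi \cite{DGLM} found that a no-slip wall damps the acoustic waves through an oscillating boundary layer; see also \cite{JM}. For the two-fluid system with algebraic closure the limit was recently studied in \cite{LLZ,LL}.

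For strong solutions in domains with boundaries, uniform estimates with ill-prepared data were obtained by Masmoudi, Rousset and Sun \cite{MRS} and by Ou and Yang \cite{OY}, under slip conditions. Under the no-slip condition, the uniform existence results known to us, such as \cite{Ou,JO}, need well-prepared data. The obstruction is the boundary layer. It has amplitude one and width $\sqrt\ep$, so the velocity is not uniformly Lipschitz. To the best of our knowledge, uniform existence for no-slip walls and ill-prepared data was open even for the barotropic system. Theorems \ref{t:2d} and \ref{t:3d} settle this question.

With density variations of order one there is a second difficulty. The acoustic operator changes in time, and trapped waves exert a force on the limit flow; see M\'etivier and Schochet \cite{MS} and Bresch, Desjardins, Grenier and Lin \cite{BDGL}. Theorem \ref{t:lim} shows that, with a no-slip wall, a condition at time zero removes this force.

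Our main tool comes from the work of Piasecki and Zatorska \cite{PZ} on the two-fluid system. They pass to Lagrangian coordinates, where both continuity equations become ordinary differential equations. They then treat the system as a perturbation of a linear one with $L_p$--$L_q$ maximal regularity and exponential decay. This gives global solutions for small data. We apply the same scheme on intervals of length $O(\ep^2)$, on which even a large ill-prepared flow hardly deforms the fluid. It yields a bound for $\nabla q$ and $\ep\nabla^2u$ in terms of $w$ alone. An energy estimate for $w$ then closes without a uniform Lipschitz bound.

Several other ingredients are known. Estimates for $\dot u$ are due to Hoff \cite{Ho}, and the weighted derivative $\ep\partial_t$ is used in \cite{MRS}. The auxiliary field $L^{-1}\nabla q$ appears in \cite{SWZ}. The duality argument of Section \ref{s:serrin} comes from the theory of very weak solutions \cite{FGS}. The gradient structure of the acoustic momentum, used in Section \ref{s:limit}, is in the spirit of \cite{LM}.

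We do not treat large density variations in three dimensions, heat conduction, viscous heating, or two gases with different exponents. We also do not identify the limit when (H) fails.

\section{Lagrangian coordinates}

A strong solution has $\nabla u\in L_1L_\infty$, so its flow $X$, with $X(t_0,y)=y$, is a $C^1$ diffeomorphism of $\overline\Omega$. Put
\[
F=\nabla_yX,\qquad J=\det F,\qquad \tilde f=f\circ X,\qquad U=\tilde u.
\]
Then $F_t=\nabla U$, and \eqref{S} is equivalent to
\begin{equation}\label{lag}
\tilde\rho J=\rho(t_0),\qquad \tilde ZJ=Z(t_0),\qquad
\rho(t_0)U_t=\Div\big(A(F)\nabla U-\ep^{-1}\tilde q\cof F\big).
\end{equation}
Here $A(F)B=\mathbb S(BF^{-1})\cof F$ and $\mathbb S(B)=\mu B+\nu(\tr B)\Id$. In particular $\Div(A(\Id)\nabla U)=LU$.

We define
\[
\CQ(u,\phi)=\Div u\,\Div\phi-\tr(\nabla u\nabla\phi),
\]
and set $\sigma(u)=\det\nabla u$ if $d=3$ and $\sigma(u)=0$ if $d=2$.

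\begin{lem}\label{l:id}
We have $J_t=J\tilde\theta$ and
\begin{equation}\label{Jtt}
J_{tt}=J\big(\Div\dot u+\CQ(u,u)\big)\circ X,\qquad
\partial_t\big(J\,\CQ(u,u)\circ X\big)=J\big(2\CQ(u,\dot u)+6\sigma(u)\big)\circ X.
\end{equation}
Moreover, for $b\in W^1_4$ and $\phi\in W^1_2$,
\begin{equation}\label{null}
\Big|\int b\,\CQ(u,\phi)\Big|\le C\int|\nabla b||u||\nabla\phi|,\qquad
\Big|\int b\,\sigma(u)\Big|\le C\int|\nabla b||u||\nabla u|^2.
\end{equation}
\end{lem}

\begin{proof}
We have $\det(F+\tau BF)=J\det(\Id+\tau B)$. Hence the first three derivatives of $\det$ at $F$ in the direction $BF$ are $J\tr B$, $J((\tr B)^2-\tr B^2)$, and $6J\det B$ or $0$ according as $d=3$ or $2$. Since $F_t=(\nabla u\circ X)F$ and $F_{tt}=(\nabla\dot u\circ X)F$, the chain rule gives the identities. For \eqref{null}, write
\[
\CQ(u,\phi)=\Div(u\Div\phi-u\cdot\nabla\phi),\qquad \det\nabla u=\Div(u_1\nabla u_2\times\nabla u_3),
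\]
and integrate by parts, using $u|_{\partial\Omega}=0$.
\end{proof}

The next statement is for fixed $\ep$. Its proof follows the scheme of \cite{PZ}, with a linear estimate that allows a measurable density.

\begin{prop}\label{p:loc}
Let $\rho_0^{\pm1},Z_0^{-1}\in L_\infty$, $Z_0\in W^1_4$ and $u_0\in W^2_2\cap\Wo$, with $\rho_0,Z_0>0$. Then \eqref{S} has a unique strong solution on an interval whose length depends only on $\ep$ and on bounds for these norms.
\end{prop}

\begin{proof}
Constants here may depend on those quantities. For $T\le1$ let
\begin{align*}
\|U\|_{\mathcal X}&=\|U\|_{L_\infty W^2_2\cap L_rW^2_4}+\|U_t\|_{C([0,T];L_2)\cap L_2\Wo},\\
\|G\|_{\mathcal G}&=\|G\|_{L_\infty W^1_2\cap L_rW^1_4}+\|G_t\|_{L_2L_2}.
\end{align*}
Consider $\rho_0U_t-LU=\Div G$ with $U(0)=u_0$ and zero boundary values. The derivative $U_t$ solves the same problem with source $\Div G_t$ and initial value $\rho_0^{-1}(Lu_0+\Div G(0))\in L_2$. The energy method gives existence and bounds $U_t$ in $C([0,T];L_2)\cap L_2\Wo\subset L_rL_4$. Elliptic regularity, see (A1) in the Appendix, then gives
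\[
\|U\|_{\mathcal X}\le C(\|u_0\|_{W^2_2}+\|G\|_{\mathcal G}),
\]
with $C$ independent of $T$.

Problem \eqref{lag} has this form with $F=\Id+\int_0^t\nabla U$ and
\[
G(U)=(A(F)-A(\Id))\nabla U-\ep^{-2}p(Z_0/J)\cof F.
\]
On the ball $\|U\|_{\mathcal X}\le R$ we have $\|F-\Id\|_{L_\infty W^1_4}\le T^{1/2}R$ and $\||\nabla U|^2\|_{L_2L_2}\le CT^{1/2}R^2$. The space $W^1_4$ is an algebra and multiplies $W^1_2$. Hence, for small $T$,
\[
\|G(U)\|_{\mathcal G}\le C+C(R)T^{1/2},\qquad
\|G(U_1)-G(U_2)\|_{\mathcal G}\le C(R)T^{1/2}\|U_1-U_2\|_{\mathcal X}.
\]
The contraction principle gives a solution for large $R$ and small $T$. The map $X=y+\int_0^tU$ is the identity on $\partial\Omega$ and is $C^1$-close to the identity, so we can return to Eulerian variables. Every strong solution yields an element of $\mathcal X$, so the last estimate also gives uniqueness.
\end{proof}

\section{Uniform estimates}

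Throughout this section we consider a strong solution with data \eqref{data}, and a bounded interval $I=(t_0,t_1)$ in its life span, such that
\begin{equation}\label{A}
\ep M\le\delta_0,\qquad \ep^{1-d/4}\CN(I)\le\delta_0.
\end{equation}
The constant $\delta_0\in(0,1)$ will be decreased finitely many times. The constants $C$ do not depend on it.

\subsection{Preliminary estimates}

The mean of $Z$ is $1$, so $q$ vanishes somewhere and $\|q\|_{W^1_4}\le C\|\nabla q\|_4$. The ratio $\rho/Z$ is constant along trajectories. Thus \eqref{A} gives, on $I$,
\begin{equation}\label{near}
\|Z-1\|_{W^1_4}\le C\delta_0,\qquad (2M)^{-1}\le\rho\le2M.
\end{equation}
With $H(Z)=Z\int_1^Z(p(z)-p(1))z^{-2}\,dz$, the energy identity reads
\begin{equation}\label{en}
\frac{dE}{dt}+\mu\|\nabla u\|_2^2+\nu\|\theta\|_2^2=0,\qquad
E=\int\Big(\frac12\rho|u|^2+\ep^{-2}H(Z)\Big).
\end{equation}
We have $E(0)\le C$, and on $I$ the energy is comparable to $\|u\|_2^2+\|q\|_2^2$.

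By \eqref{S2} and (A1),
\begin{equation}\label{ell}
\ep\|u\|_{W^2_k}\le C(\|\nabla q\|_k+\|w\|_k),\qquad k\in\{2,4\}.
\end{equation}
Since $\|f\|_4\le C\|f\|_2^{1-d/4}\|\nabla f\|_2^{d/4}$ on $\Wo$, it follows that
\begin{equation}\label{ell2}
\ep\|u\|_{W^2_2}\le CN,\qquad \|w\|_{L_r(I;L_4)}+\ep\|u\|_{L_r(I;W^2_4)}\le C\CN(I).
\end{equation}
We also need the Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|\nabla u\|_4^2\le C\|u\|_4\|u\|_{W^2_4},\qquad
\|\nabla u\|_4\le C\|u\|_4^{\beta}\|u\|_{W^2_2}^{1-\beta},\quad \beta=\frac1{2d-1}.
\end{equation}
The second one and \eqref{ell2} give
\begin{equation}\label{conv}
\ep\|u\|_4\|\nabla u\|_4\le C\big(\ep\|u\|_4^{2d}\big)^\beta N^{1-\beta}\le CN.
\end{equation}

\subsection{Exponential decay}

Let $L^{-1}$ be the inverse of $L$ with zero boundary values, and let $\CT=\Div L^{-1}\nabla$ be the Cosserat operator. For $k\in\{2,4\}$ it is bounded on $W^1_k/\R$, which we equip with the norm $\|\nabla\cdot\|_k$.

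\begin{lem}\label{l:semi}
There are $C_*,c_*>0$ such that $\|e^{-\tau\CT}\|_{\mathcal L(W^1_k/\R)}\le C_*e^{-c_*\tau}$ for $\tau\ge0$ and $k\in\{2,4\}$.
\end{lem}

\begin{proof}
As $\CT$ is bounded, it suffices to show that $\lambda+\CT$ is invertible when $\operatorname{Re}\lambda\ge0$. Represent classes by functions of mean zero. The equation $(\lambda+\CT)g=f$ means
\[
\lambda g+\Div v=f,\qquad Lv=\nabla g,\qquad v|_{\partial\Omega}=0.
\]
For $\lambda=0$ this is the Stokes problem with divergence $f$ and pressure $g-\nu f$, which is uniquely solvable by (A2). For $\lambda\ne0$ it is equivalent to
\[
\mu\Delta v+(\nu+\lambda^{-1})\nabla\Div v=\lambda^{-1}\nabla f,
\]
which is uniquely solvable by (A1).
\end{proof}

\begin{prop}\label{p:decay}
If \eqref{A} holds with $\delta_0$ small enough, then for $t\in I$ and $k\in\{2,4\}$,
\begin{equation}\label{decay}
\|\nabla q(t)\|_k\le Ce^{-c(t-t_0)/\ep^2}\|\nabla q(t_0)\|_k
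+\frac C{\ep^2}\int_{t_0}^te^{-c(t-t')/\ep^2}\|w(t')\|_k\,dt'.
\end{equation}
Consequently,
\begin{equation}\label{decay2}
\sup_I\big(\|\nabla q\|_2+\ep^{d/4}\|\nabla q\|_4\big)+\|\nabla q\|_{L_r(I;L_4)}
\le C\big(N(t_0)+\|w\|_{L_\infty(I;L_2)}+\|\nabla w\|_{L_2(I;L_2)}\big).
\end{equation}
\end{prop}

\begin{proof}
Fix $\Lambda\ge1$ with $2C_*e^{-c_*\Lambda/2}\le\frac12$. Let $I_*=(t_*,t_*+\Lambda\ep^2)\cap I$ with $t_*\in[t_0,t_1)$, and use Lagrangian coordinates starting at $t_*$. By \eqref{ell2}, H\"older's inequality and $2/r=d/4$,
\[
\int_{I_*}\|u\|_{W^2_4}\,dt\le C\ep^{-1}(\Lambda\ep^2)^{1-1/r}\CN(I)\le C\Lambda\delta_0.
\]
For small $\delta_0$, the equation $F_t=(\nabla u\circ X)F$ and \eqref{near} therefore give
\[
\|F-\Id\|_{W^1_4}+\|\tilde K-1\|_{W^1_4}\le\delta:=C\Lambda\delta_0\qquad\text{on }I_*.
\]
In particular $\|\nabla q\|_k\le2\|\nabla\tilde q\|_k$.

Put $v=\ep U$. By \eqref{lag} and the identity $\Div\cof F=0$,
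\[
\Div(A(F)\nabla v)-(\cof F)\nabla\tilde q=J\tilde\rho\tilde w.
\]
Hence $Lv=\nabla\tilde q+f$, where
\[
\|f\|_k\le C\|w\|_k+C\delta\big(\|v\|_{W^2_k}+\|\nabla\tilde q\|_k\big).
\]
For small $\delta$, (A1) gives $\|v\|_{W^2_k}\le C(\|w\|_k+\|\nabla\tilde q\|_k)$, and so $\|f\|_k\le C(\|w\|_k+\delta\|\nabla\tilde q\|_k)$.

In the time variable $\tau=(t-t_*)/\ep^2$, the first equation of \eqref{S2} reads
\[
\partial_\tau\tilde q=-\tilde K\tr(\nabla v\,F^{-1})=-\CT\tilde q+g,
\]
with
\[
g=-\Div L^{-1}f+\big(\Div v-\tilde K\tr(\nabla v\,F^{-1})\big),\qquad
\|\nabla g\|_k\le C(\|w\|_k+\delta\|\nabla\tilde q\|_k).
\]
The transport term has disappeared, so no derivative is lost. For small $\delta$, Duhamel's formula, Lemma \ref{l:semi} and Gronwall's inequality give
\[
\|\nabla q(t)\|_k\le2C_*e^{-c_*\tau/2}\|\nabla q(t_*)\|_k+C\ep^{-2}\int_{t_*}^t\|w\|_k\,dt',\qquad t\in I_*.
\]
At $\tau=\Lambda$ the first coefficient is at most $\frac12$. Iterating over consecutive intervals of length $\Lambda\ep^2$ yields \eqref{decay}. Young's convolution inequality and $2/r=d/4$ give \eqref{decay2}.
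\end{proof}

\subsection{Estimate of the material derivative}

\begin{prop}\label{p:main}
There are $\delta_0>0$ and $C_0\ge1$ such that, if \eqref{A} holds and
\begin{equation}\label{small}
\CU(I)\le\delta_0,\qquad \|q\theta\|_{L_2(I;L_2)}\le\delta_0\,\CN(I),
\end{equation}
then $\CN(I)\le C_0N(t_0)$.
\end{prop}

\begin{proof}
We write $\CN=\CN(I)$ and $\CU=\CU(I)$.

\emph{Step 1: an identity.} Let $\tilde\phi\in\Wo$ be independent of time and $\phi=\tilde\phi\circ X^{-1}$. The weak form of \eqref{lag} is
\[
\int\rho\dot u\cdot\phi+\int\mathbb S(\nabla u):\nabla\phi-\ep^{-1}\int q\Div\phi=0.
\]
We differentiate it in time in Lagrangian variables. The material derivatives of $\nabla u$ and $\nabla\phi$ are $\nabla\dot u-(\nabla u)^2$ and $-\nabla\phi\nabla u$. Using also \eqref{S2}, we get
\[
\langle\rho(t_0)U_{tt},\tilde\phi\rangle+\int\mathbb S(\nabla\dot u):\nabla\phi+\ep^{-2}\int K\theta\Div\phi
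=\ep^{-1}\int q\,\CQ(u,\phi)+\int O(|\nabla u|^2|\nabla\phi|).
\]
Thus $\rho(t_0)U_{tt}\in L_2(I;W^{-1}_2)$, and we may take $\tilde\phi=\ep^2U_t$. Since $|K-Z^{-1}|\le C\ep|q|$, this gives
\begin{equation}\label{id1}
\frac12\frac d{dt}\int\rho|w|^2+\int\mathbb S(\nabla w):\nabla w+\int\frac\theta Z\Div\dot u
=\int q\,\CQ(u,w)+\mathcal R,
\end{equation}
where
\[
|\mathcal R|\le C\big(\ep\|\nabla u\|_4^2+\|q\theta\|_2\big)\|\nabla w\|_2.
\]

Put $b=(Z^{-1}-1)/\ep$, so that $|\nabla b|\le C|\nabla q|$. By \eqref{lag},
\[
(\theta/Z)\circ X=J_t/Z(t_0)=\ep\,\partial_t\tilde b.
\]
Hence \eqref{Jtt} gives
\begin{align*}
\int\frac\theta Z\Div\dot u\,dx
&=\int\frac{J_tJ_{tt}}{Z(t_0)}\,dy-\ep\int\partial_t\tilde b\;J\,\CQ(u,u)\circ X\,dy\\
&=\frac d{dt}\int\Big(\frac{\theta^2}{2Z}-\ep b\,\CQ(u,u)\Big)dx+\int b\big(2\CQ(u,w)+6\ep\sigma(u)\big)dx.
\end{align*}
Inserting this in \eqref{id1}, we obtain
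\begin{multline}\label{id2}
\frac d{dt}\int\Big(\frac12\rho|w|^2+\frac{\theta^2}{2Z}-\ep b\,\CQ(u,u)\Big)+\int\mathbb S(\nabla w):\nabla w\\
=\int(q-2b)\CQ(u,w)-6\ep\int b\,\sigma(u)+\mathcal R.
\end{multline}

\emph{Step 2: the right-hand side.} Let $h=\|u\|_4(\|\nabla q\|_4+\ep\|u\|_{W^2_4})$. By \eqref{null} and \eqref{GN}, the right-hand side of \eqref{id2} is bounded by
\[
C(h+\|q\theta\|_2)\|\nabla w\|_2+Ch^2.
\]
By \eqref{ell2} and $1/r+1/s=1/2$ we have $\|h\|_{L_2(I)}\le C\CU\CN$. So, by \eqref{small}, the integral of this bound over $I$ is at most $C\delta_0\CN^2$.

\emph{Step 3: the correction term.} Let $Y=\sup_I\ep\|u\|_4^{2d}$. We have
\[
\ep\Big|\frac d{dt}\Big(\int\rho|u|^4\Big)^{d/2}\Big|\le C\|u\|_4^{2d-1}\|w\|_4,
\qquad \frac{2d-1}s+\frac1r=1.
\]
Therefore
\begin{equation}\label{Y}
Y\le CN(t_0)+C\CU^{2d-1}\CN\le CN(t_0)+C\delta_0\CN.
\end{equation}
By \eqref{null} and \eqref{conv},
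\[
\ep\Big|\int b\,\CQ(u,u)\Big|\le C\|\nabla q\|_2\,\ep\|u\|_4\|\nabla u\|_4\le CY^\beta\CN^{2-\beta}.
\]

\emph{Step 4: conclusion.} Integrating \eqref{id2}, we find
\[
\sup_I\big(\|w\|_2^2+\|\theta\|_2^2\big)+\|\nabla w\|_{L_2(I;L_2)}^2
\le CN(t_0)^2+CY^\beta\CN^{2-\beta}+C\delta_0\CN^2.
\]
Together with \eqref{decay2} and \eqref{Y}, this gives
\[
\CN^2\le CN(t_0)^2+CN(t_0)^\beta\CN^{2-\beta}+C\delta_0^\beta\CN^2.
\]
The claim follows for small $\delta_0$ by Young's inequality.
\end{proof}

\subsection{A bound for the velocity in three dimensions}\label{s:serrin}

For $d=2$ the norm $\CU$ is controlled by the energy. For $d=3$ we estimate it by duality. Only $\theta$ enters the estimate, and not its time derivative. Put
\[
\Theta(I)=\|\theta\|_{L_8(I;L_2)},\qquad \ell(I)=\min\{|I|,1\}^{1/8}.
\]

\begin{lem}\label{l:serrin}
Let $d=3$. There is $\eta=\eta(\Omega,\mu)>0$ such that, if $\|\rho-1\|_\infty\le2\eta$ on $I$, then
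\[
\CU(I)\le C\big(\ell(I)\|u(t_0)\|_4+\Theta(I)+\CU(I)^2\big).
\]
\end{lem}

\begin{proof}
Let $\|f\|_{L_{8/7}(I;L_{4/3})}\le1$. Consider the backward problem
\[
-\rho\phi_t-\mu\Delta\phi+\nabla\pi=f,\qquad \Div\phi=0,\qquad \phi|_{\partial\Omega}=0,\qquad \phi(t_1)=0,
\]
with $\int\pi\,dx=0$. For small $\eta$, maximal regularity (A3) and a Neumann series in $(\rho-1)\phi_t$ give a solution such that
\[
\|\phi_t\|_{L_{8/7}L_{4/3}}+\|\phi\|_{L_{8/7}W^2_{4/3}}+\|\nabla\pi\|_{L_{8/7}L_{4/3}}+\|\nabla\phi\|_{L_{4/3}L_2}\le C.
\]
It follows that $\|\phi(t_0)\|_{4/3}\le C\ell(I)$. Also $\|\pi\|_{L_{8/7}L_2}\le C$, because $W^1_{4/3}\subset L_2$.

Test the momentum equation with $\phi$. The singular pressure term drops out, and we get
\[
\int_I\!\int u\cdot f=\int(\rho u\cdot\phi)(t_0)+\int_I\!\int\big(\rho u\otimes u:\nabla\phi-\theta\pi\big).
\]
Since $\|u\otimes u\|_{L_4(I;L_2)}\le\CU(I)^2$, the claim follows on taking the supremum over $f$.
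\end{proof}

As $\rho/Z$ is transported, we may decrease $\delta_0$ so that \eqref{A} and $\|\rho_0-1\|_\infty\le\eta$ imply $\|\rho-1\|_\infty\le2\eta$ on $I$. From now on $\delta_0$ is fixed.

\begin{cor}\label{c:3d}
Let $d=3$ and $\|\rho_0-1\|_\infty\le\eta$. There is $\delta_1>0$ such that \eqref{A} and
\[
\ell(I)\|u(t_0)\|_4+\Theta(I)\le\delta_1
\]
imply $\CU(I)\le\delta_0$ and $\CN(I)\le C_0N(t_0)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{l:serrin} on $(t_0,t)$. The function $\CU(t_0,t)$ is continuous in $t$ and vanishes at $t_0$, so $\CU(I)\le C\delta_1$ if $\delta_1$ is small. Moreover,
\[
\|q\theta\|_{L_2(I;L_2)}\le C\|\nabla q\|_{L_{8/3}(I;L_4)}\Theta(I)\le C\delta_1\CN(I).
\]
Thus \eqref{small} holds for small $\delta_1$, and Proposition \ref{p:main} applies.
\end{proof}

\subsection{Proof of Theorems \ref{t:2d} and \ref{t:3d}}

The function $t\mapsto\CN(0,t)$ is continuous and tends to $N(0)\le N_*$ as $t\to0$. As long as \eqref{A} holds on $(0,t)$, the bounds \eqref{near} and \eqref{ell2} control all the norms in Proposition \ref{p:loc}, so the solution can be continued. It therefore suffices to bound $\CN(0,t)$ independently of $\ep$ by a continuity argument.

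Let $d=2$, and suppose that \eqref{A} holds on $(0,t)$. For $I\subset(0,t)$ put $\mathcal D(I)=\|\nabla u\|_{L_2(I;L_2)}$. Ladyzhenskaya's inequality and \eqref{en} give $\CU(I)^2\le C\mathcal D(I)$. Moreover $\|q\|_\infty\le C\|q\|_2^{1/3}\|\nabla q\|_4^{2/3}$, and hence
\[
\|q\theta\|_{L_2(I;L_2)}\le\|q\|_{L_6(I;L_\infty)}\|\theta\|_{L_3(I;L_2)}
\le C\CN(I)^{2/3}\,\mathcal D(I)^{2/3}\,\CN(I)^{1/3}.
\]
So \eqref{small} holds when $\mathcal D(I)$ is below a fixed constant. By \eqref{en}, $(0,t)$ splits into at most $n$ such intervals, with $n$ independent of $t$ and $\ep$. Proposition \ref{p:main} gives
\[
\CN(0,t)\le nC_0^nN_*.
\]
Choose $\ep_0$ with $\ep_0M\le\delta_0$ and $\ep_0^{1/2}nC_0^nN_*<\delta_0$. Then \eqref{A} never fails, and Theorem \ref{t:2d} follows.

Let $d=3$. Choose $T\le1$ and $\ep_0$ so that
\[
T^{1/8}\big(\|u_0\|_4+2C_0N_*\big)\le\delta_1,\qquad \ep_0M\le\delta_0,\qquad 2\ep_0^{1/4}C_0N_*\le\delta_0
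\]
for all data satisfying \eqref{data}. Suppose that $t\le T$ and $\CN(0,t)\le2C_0N_*$. Then \eqref{A} holds and $\Theta(0,t)\le2T^{1/8}C_0N_*$. Corollary \ref{c:3d} gives $\CN(0,t)\le C_0N_*$ and $\CU(0,t)\le\delta_0$. This proves Theorem \ref{t:3d}. \qed

\section{The incompressible limit}\label{s:limit}

In Sections \ref{s:weak}--\ref{s:pf} we work under the assumptions of Theorem \ref{t:lim}. Constants may depend on $T$ and on the bound for $\CN+\CU$. Condition \eqref{A} holds for small $\ep$. We usually omit the index $\ep$ and pass to subsequences without comment.

\subsection{Weak limits}\label{s:weak}

We have $Z\to1$ uniformly and $u\rightharpoonup\bar u$ in $L_2\Wo\cap L_sL_4$. The density converges to some $\bar\rho$ in $C([0,T];W^{-1}_2)$, so $\rho u\rightharpoonup\bar\rho\bar u$. Hence $\Div\bar u=0$, and $\bar\rho$ solves the continuity equation.

By (A4), $\bar\rho\in C([0,T];L_2)$ and $\|\bar\rho(t)\|_2=\|\bar\rho_0\|_2$. Since $\int\rho^2/Z$ is conserved, the $L_2$ norms converge uniformly in time. Therefore
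\begin{equation}\label{rho}
\rho\to\bar\rho\quad\text{in }C([0,T];L_k),\qquad k<\infty.
\end{equation}
Put $u'=u-\bar u$, and let $\mathfrak R$ be the weak limit of $\rho u'\otimes u'$ in $L_2L_2$. Solenoidal test functions give
\begin{equation}\label{Rey}
\partial_t(\bar\rho\bar u)+\Div(\bar\rho\bar u\otimes\bar u)-\mu\Delta\bar u+\nabla\pi=-\Div\mathfrak R,
\end{equation}
with initial value $\bar u_0$.

\begin{lem}\label{l:P}
$\PP(\rho u')\to0$ in $L_2L_2$.
\end{lem}

\begin{proof}
Let $\Pi_j$ be the orthogonal projection onto the first $j$ Stokes eigenfunctions. For $\psi\in V$, the function $\int\rho u\cdot\psi\,dx$ is bounded in $W^1_2(0,T)$. Hence $\Pi_j(\rho u')\to0$ in $L_2L_2$ for each $j$.

Take $\rho_\delta\in C([0,T];C^1(\overline\Omega))$ with $\|\rho_\delta-\bar\rho\|_{L_\infty L_4}\le\delta$. By \eqref{rho},
\[
\limsup_{\ep\to0}\|(\PP-\Pi_j)(\rho u')\|_{L_2L_2}\le C\delta+C_\delta\|\PP-\Pi_j\|_{\mathcal L(W^1_2,L_2)}.
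\]
The last norm tends to zero by Rellich's theorem. Let $j\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{lem}\label{l:eneq}
We have $\bar u\in C([0,T];L_2)$, $\bar u(0)=\bar u_0$, and
\[
\frac d{dt}\int\frac12\bar\rho|\bar u|^2+\mu\|\nabla\bar u\|_2^2=\int\mathfrak R:\nabla\bar u.
\]
\end{lem}

\begin{proof}
Consider the linear problem
\[
\bar\rho(z_t+\bar u\cdot\nabla z)-\mu\Delta z+\nabla\pi=f,\qquad z(t)\in V.
\]
We have $\|\bar u\cdot\nabla z\|_2\le C\|\bar u\|_4\|\nabla z\|_2^{1-d/4}\|z\|_{W^2_2}^{d/4}$ and $\bar u\in L_sL_4$. Use the Galerkin method in the Stokes basis, testing with $z_t$ and $\PP\Delta z$. For $f\in L_2L_2$ and $z(0)\in V$ it gives a solution in $W^1_2(0,T;L_2)\cap L_2W^2_2$. This solution satisfies the energy equality, by the continuity equation for $\bar\rho$. The backward problem is solved in the same way.

Approximate $-\Div\mathfrak R$ in $L_2V'$ and $\bar u_0$ in $L_2$ by such data. By the energy equality, the solutions converge in $C([0,T];L_2)\cap L_2V$. The limit $z$ is a weak solution and satisfies the energy equality. The difference $z-\bar u\in L_\infty L_2\cap L_2V$ is a weak solution with zero data. Testing it with the solutions of the backward problem gives $z=\bar u$.
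\end{proof}

\subsection{Damping at the wall}

We measure the acoustic waves by $m(t)=\|q\|_2+\|\theta\|_{(W^1_2)'}$.

\begin{prop}\label{p:wall}
Under {\rm(H)}, $\displaystyle\lim_{h\to0}\,\limsup_{\ep\to0}\,\frac1h\int_0^hm\,dt=0$.
\end{prop}

\begin{proof}
\emph{Step 1: the pressure on the wall.} Let $\psi\in C^\infty(\overline\Omega)$, scalar if $d=2$ and vector-valued if $d=3$. For $g\in W^1_2$,
\[
\int_\Omega\nabla g\cdot\curl\psi=\int_{\partial\Omega}g\,n\cdot\curl\psi.
\]
This vanishes for all $\psi$ if and only if the trace of $g$ is locally constant.

Let $\chi$ be a cut-off at scale $\delta=\sqrt\ep$, equal to $1$ near $\partial\Omega$ and supported in the layer $\Omega_\delta$ of width $\delta$ along $\partial\Omega$. Put $\Psi=\curl(\chi\psi)$. Then $\Psi=\curl\psi$ on $\partial\Omega$, and
\[
\|\Psi\|_2\le C_\psi\delta^{-1/2},\qquad \|\nabla\Psi\|_2\le C_\psi\delta^{-3/2}.
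\]
Since $w=0$ on $\partial\Omega$, we have $\|w\|_{L_2(\Omega_\delta)}\le C\delta\|\nabla w\|_2$. The trace inequality and \eqref{ell2} give $\ep\|\nabla u\|_{L_2(\partial\Omega)}\le C\ep^{1/2}\|\nabla u\|_2^{1/2}$. Using \eqref{S2} and integrating the viscous term by parts, we obtain
\begin{equation}\label{wall}
\Big|\int\nabla q\cdot\curl\psi\Big|=\Big|\int(\ep Lu-\rho w)\cdot\Psi\Big|\le C_\psi\,\ep^{1/4}G,
\end{equation}
where $G=1+\|\nabla u\|_2+\|\nabla w\|_2$ satisfies $\int_0^TG^2\le C$.

\emph{Step 2: rescaling.} Suppose that the claim is false. Then there are $a>0$, $h_n\to0$ and $\ep_n\le h_n^8$ such that the mean of $m$ over $(0,h_n)$ is at least $2a$. Since $m$ is bounded, the set $\{t<h_n:m\ge a\}$ has measure at least $ch_n$. Extend $G$ by zero. The maximal function of $G^2$ exceeds $h_n^{-2}$ only on a set of measure at most $Ch_n^2$. So, for large $n$, there is $t_n\in(0,h_n)$ with
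\begin{equation}\label{tn}
m(t_n)\ge a,\qquad \frac1l\int_{t_n}^{t_n+l}G^2\,dt\le h_n^{-2}\quad\text{for all }l>0.
\end{equation}

Let $(\hat\rho_n,\hat u_n,\hat q_n)(\tau)=(\rho,u,q)(t_n+\ep_n\tau)$. By \eqref{rho}, $\hat\rho_n\to\bar\rho_0$ in $L_2$, locally uniformly in $\tau\ge0$. The functions $\hat q_n$ are bounded in $W^1_2$, and $\hat u_n$, $\Div\hat u_n$ are bounded in $L_2$. By \eqref{S2},
\[
\partial_\tau\hat q_n=-K\theta-\ep u\cdot\nabla q,\qquad
\hat\rho_n\partial_\tau\hat u_n+\nabla\hat q_n=\ep Lu-\ep\rho\,u\cdot\nabla u.
\]
Here $K\to1$ uniformly. Moreover,
\[
\|\ep u\cdot\nabla q\|_{4/3}\le C\ep^{1-1/(2d)},\qquad \|\ep u\cdot\nabla u\|_1\le C\ep^{1/2},
\]
and $\ep Lu\to0$ in distributions. By \eqref{conv}, $\partial_\tau\hat u_n=w-\ep u\cdot\nabla u$ is bounded in $L_2$.

By the Arzel\`a--Ascoli theorem, $\hat q_n\to\hat q$ in $L_2$ and $\Div\hat u_n\to\Div\hat u$ in $(W^1_2)'$, locally uniformly in $\tau$. The limit solves
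\[
\partial_\tau\hat q+\Div\hat u=0,\qquad \bar\rho_0\partial_\tau\hat u+\nabla\hat q=0,\qquad \hat u\cdot n|_{\partial\Omega}=0.
\]
Also $\hat q\in L_\infty(\R_+;W^1_2)$, and $\hat q$ has mean zero because $|\int q|\le C\ep\|q\|_2^2$. By \eqref{wall}, \eqref{tn} and $\ep_n^{1/2}h_n^{-2}\to0$, the trace of $\hat q(\tau)$ is locally constant for almost every $\tau$.

\emph{Step 3: use of {\rm(H)}.} We have $\partial_\tau^2\hat q+\mathcal A\hat q=0$. Hence
\[
\hat q=\sum_{\omega>0}\operatorname{Re}(e^{i\omega\tau}\phi_\omega),\qquad \mathcal A\phi_\omega=\omega^2\phi_\omega,
\]
where the series converges in $L_2$ uniformly in $\tau$. Each $\phi_\omega$ is the weak limit in $W^1_2$ of $\frac2R\int_0^Re^{-i\omega\tau}\hat q\,d\tau$ as $R\to\infty$. So its trace is locally constant, and $\phi_\omega=0$ by (H). Thus $\hat q=0$ and $\Div\hat u=0$. This contradicts $m(t_n)\ge a$.
\end{proof}

\subsection{Proof of Theorem \ref{t:lim}}\label{s:pf}

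It remains to show that the waves are not generated again at later times. The energies $E^\ep$ are bounded and monotone, so we may assume that they converge pointwise. Put
\[
D(t)=\lim_{\ep\to0}E^\ep(t)-\int\frac12\bar\rho|\bar u|^2,\qquad
D^\ep(t)=\int\Big(\frac12\rho|u'|^2+\ep^{-2}H(Z)\Big).
\]
By \eqref{rho}, $D^\ep\rightharpoonup D$ weakly-$*$ in $L_\infty(0,T)$. In particular $D\ge0$ almost everywhere. Subtracting the identity of Lemma \ref{l:eneq} from \eqref{en}, we get for $t_0<t$
\begin{equation}\label{D}
D(t)+\mu\limsup_{\ep\to0}\int_{t_0}^t\|\nabla u'\|_2^2\le D(t_0)-\int_{t_0}^t\!\int\mathfrak R:\nabla\bar u.
\end{equation}

Write $\rho u'=\nabla\phi+\PP(\rho u')$ with $\int\phi\,dx=0$. Then $\|\nabla\phi\|_k\le C\|u'\|_k$ for $k\in\{2,4\}$. The product $\PP(\rho u')\otimes u'$ is bounded in $L_2L_2$ and tends to zero in $L_1L_1$ by Lemma \ref{l:P}. So $\mathfrak R$ is also the weak limit of $\nabla\phi\otimes u'$.

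Since $\bar u(t)\in V$, integration by parts and a density argument give
\[
\int\partial_i\phi\,u'_j\,\partial_j\bar u_i=\int\bar u_i\big(\partial_j\phi\,\partial_iu'_j-\partial_i\phi\Div u'\big).
\]
No derivative of the density appears here. The right-hand side is bounded by
\[
C\|\bar u\|_4\|u'\|_4\|\nabla u'\|_2\le\frac\mu2\|\nabla u'\|_2^2+C\|\bar u\|_4^s\,D^\ep.
\]
Hence \eqref{D} and Gronwall's inequality give, for almost all $t_0<t$,
\begin{equation}\label{D2}
D(t)+\frac\mu2\limsup_{\ep\to0}\int_{t_0}^t\|\nabla u'\|_2^2\le CD(t_0).
\end{equation}

On the other hand, $\int\rho|u'|^2=-\int\theta\phi+\int u'\cdot\PP(\rho u')$. Therefore
\[
D^\ep\le Cm+C\|\PP(\rho u')\|_2.
\]
By Lemma \ref{l:P} and Proposition \ref{p:wall}, $\frac1h\int_0^hD\,dt\to0$ as $h\to0$. Averaging \eqref{D2} over $t_0\in(0,h)$ shows that $D=0$ almost everywhere.

Thus $u'\to0$ and $q\to0$ in $L_2L_2$, and $\mathfrak R=0$. Inequality \eqref{D2} gives the convergence in $L_{2,\rm loc}((0,T);W^1_2)$. Now \eqref{Rey} is the momentum equation of \eqref{INS}, and Lemma \ref{l:eneq} is the energy equality. \qed

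\subsection{Proof of Theorem \ref{t:long}}

Fix $\tau\in(0,1]$ with
\[
\tau^{1/8}\big(\|\bar u\|_{L_\infty L_4}+\sup_\ep\|u_0^\ep\|_4\big)<\delta_1/2.
\]
If $T<\infty$, put $T_1=T$. If $T=\infty$, choose $T_1$ so that $\|\bar u\|_4<\delta_1/2$ on a subset of $(0,T_1)$ of positive measure. This is possible because $\bar u\in L_2L_4$. Take an integer $n>2T_1/\tau+2$ and put
\[
B=n(C_0^nN_*+\delta_0)+1.
\]
For small $\ep$, the bound $\CN\le B$ implies \eqref{A}. If the theorem fails, then along a sequence $\ep\to0$ there are finite times $T_\ep\le T$ with
\begin{equation}\label{hit}
\CN(0,T_\ep)+\CU(0,T_\ep)=B.
\end{equation}
We may assume that $T_\ep\to T_\infty\in[0,\infty]$.

Theorem \ref{t:lim} applies on every $(0,t)$ with $t<T_\infty$, and by (A5) the limit is $\bar u$. Along a subsequence, for almost every $t<T_\infty$, we then have
\begin{equation}\label{good}
u^\ep(t)\to\bar u(t)\ \text{ in }L_4,\qquad E^\ep(t)\to\tfrac12\|\bar u(t)\|_2^2.
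\end{equation}
Since $\|\theta\|_2\le B$, we also have $\Theta(0,t)\to0$ for $t<T_\infty$. By \eqref{en},
\[
\Theta(t,T_\ep)^8\le\min\big\{B^8(T_\ep-t),\ CB^6E^\ep(t)\big\}.
\]
Use the first bound if $T_\infty<\infty$. If $T_\infty=\infty$, use the second, at times where \eqref{good} holds and $\|\bar u(t)\|_2$ is small. In both cases $\Theta(0,T_\ep)\to0$.

We can now divide $(0,T_\ep)$ into at most $n$ intervals with the following properties.
\begin{itemize}
\item Their left endpoints do not depend on $\ep$. Each is either $0$ or a time at which \eqref{good} holds and $\|\bar u\|_4\le\|\bar u\|_{L_\infty L_4}$.
\item Each interval has length at most $\tau$, or else starts at a time at which $\|\bar u\|_4<\delta_1/2$.
\end{itemize}
For small $\ep$, Corollary \ref{c:3d} applies on each of them. Hence
\[
\CN(0,T_\ep)+\CU(0,T_\ep)\le n(C_0^nN_*+\delta_0)<B,
\]
which contradicts \eqref{hit}. \qed

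\section*{Appendix}

We list the classical results used above. The domain $\Omega$ is bounded and smooth.

\begin{itemize}
\item[(A1)] Let $\mu>0$, $\zeta\in\mathbb C$ with $\operatorname{Re}\zeta\ge0$, and $k\in\{2,4\}$. Then $\mu\Delta+\zeta\nabla\Div$ is an isomorphism from $W^2_k\cap\Wo$ onto $L_k$. This follows from the Lax--Milgram lemma and the estimates of \cite{ADN} for strongly elliptic systems.

\item[(A2)] Let $f\in W^1_k$ have mean zero, $1<k<\infty$. The problem $\mu\Delta v=\nabla\pi$, $\Div v=f$, $v|_{\partial\Omega}=0$, $\int\pi=0$ has a unique solution in $W^2_k\times W^1_k$. The projection $\PP$ is bounded on $L_k$. See \cite[Chapters III and IV]{Ga}.

\item[(A3)] Let $1<a,k<\infty$ and $g\in L_a(0,T;L_k)$. The Stokes problem $\phi_t-\mu\Delta\phi+\nabla\pi=g$, $\Div\phi=0$, with zero initial and boundary values, has a unique solution such that
\[
\|\phi_t\|_{L_aL_k}+\|\phi\|_{L_aW^2_k}+\|\nabla\pi\|_{L_aL_k}\le C\|g\|_{L_aL_k},
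\]
with $C$ independent of $T$ \cite{GS}. For $d=3$ the Stokes semigroup $S(t)$ satisfies $\|\nabla S(t)\PP g\|_2\le Ct^{-7/8}\|g\|_{4/3}$ \cite{Gi}. The Hardy--Littlewood--Sobolev inequality then gives $\|\nabla\phi\|_{L_{4/3}L_2}\le C\|g\|_{L_{8/7}L_{4/3}}$.

\item[(A4)] If $\bar u\in L_2(0,T;V)$, every bounded weak solution of $\partial_t\bar\rho+\Div(\bar\rho\bar u)=0$ belongs to $C([0,T];L_2)$ and conserves its $L_2$ norm \cite{DL}.

\item[(A5)] For $d=3$, weak solutions of the incompressible Navier--Stokes equations in $L_\infty L_2\cap L_2V\cap L_8L_4$ are determined by their initial value \cite[Chapter V]{So}.
\end{itemize}

\end{document}
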